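\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\jm}{\langle m\rangle}

\begin{document}

\title[Rough operators below $L\log L$]{Rough Marcinkiewicz integrals and maximal functions in the plane below $L\log L$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Marcinkiewicz integral in the plane is shown to be of weak type $(1,1)$ when its kernel $\Omega$ belongs to $L(\log L)^{1/2}$ or to $H^1$ of the circle. The exponent $1/2$ is sharp. As a consequence the rough maximal operator $M_\Omega$ is of weak type $(1,1)$ for $\Omega\in L(\log L)^{1/2}$. This improves the $L\log L$ conditions of Fan--Sato and Christ--Rubio de Francia.
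\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be an integrable function on $\T=\R/\Z$. We identify $\T$ with the unit circle by $e(\theta)=(\cos2\pi\theta,\sin2\pi\theta)$, and extend $\Omega$ to $\R^2\setminus\{0\}$ as a homogeneous function of degree zero. The associated maximal function is
\[
M_\Omega f(x)=\sup_{t>0}\frac1{t^2}\int_{|y|\le t}|\Omega(y)f(x-y)|\,dy,
\]
and when $\int\Omega=0$ the Marcinkiewicz integral is
\[
\mu_\Omega f(x)=\Big(\int_0^\infty\Big|\int_{|y|\le t}\frac{\Omega(y)}{|y|}f(x-y)\,dy\Big|^2\frac{dt}{t^3}\Big)^{1/2}.
\]
Stein \cite{St} introduced $\mu_\Omega$ and proved that it is of weak type $(1,1)$ for H\"older continuous $\Omega$. Walsh \cite{W} showed that it is bounded on $L^2$ if $\Omega\in L(\log L)^{1/2}$, and that no smaller power of the logarithm suffices. Boundedness on $L^p$, $1<p<\infty$, holds under Walsh's condition by Al-Salman, Al-Qassem, Cheng and Pan \cite{AACP}, and for $\Omega$ in the real Hardy space $H^1(\T)$ by Ding, Fan and Pan \cite{DFP}. Neither of these two classes contains the other.

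At $p=1$ the theorem of Fan and Sato \cite{FS} requires $\Omega\in L\log L$, which is stronger than both conditions. This leaves the question whether the hypotheses of the $L^p$ theory already imply the weak type $(1,1)$ inequality. In the plane they do.

\begin{theorem}
{\rm(i)} Let $X$ be $L(\log L)^{1/2}(\T)$ or $H^1(\T)$, and let $\Omega\in X$ have mean zero. Then for all $f\in L^1(\R^2)$ and $\alpha>0$,
\[
|\{x:\mu_\Omega f(x)>\alpha\}|\le C\alpha^{-1}\|\Omega\|_X\|f\|_1 .
\]
{\rm(ii)} For all $\Omega\in L(\log L)^{1/2}(\T)$, $f\in L^1(\R^2)$ and $\alpha>0$,
\[
|\{x:M_\Omega f(x)>\alpha\}|\le C\alpha^{-1}\|\Omega\|_{L(\log L)^{1/2}}\|f\|_1 .
\]
\end{theorem}

In particular, for $\Omega$ as in (ii) and locally integrable $f$, the means $t^{-2}\int_{|y|\le t}\Omega(y)f(x-y)\,dy$ converge almost everywhere to $\pi f(x)\int_\T\Omega$ as $t\to0$.

The exponent in (i) cannot be lowered, because of the obstruction found by Walsh for $L^2$. Let $\Omega_0(\theta)=\theta^{-1}\log^{-3/2}(1/\theta)\1_{(0,1/8)}(\theta)$ and $\Omega=\Omega_0-\int\Omega_0$. Then $\Omega\in L(\log L)^a$ for every $a<1/2$. Splitting the integral at $\theta=1/t$ gives
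\[
\int\Omega(\theta)\frac{\sin(t\sin2\pi\theta)}{t\sin2\pi\theta}\,d\theta
=2(\log t)^{-1/2}+O\big((\log t)^{-3/2}\big),\qquad t\to\infty .
\]
Hence $f=e^{ix_2}\1_{\{|x|\le R\}}$ satisfies $\mu_\Omega f\ge c(\log\log R)^{1/2}$ on $\{|x|\le R/2\}$ for large $R$, and $\mu_\Omega$ is not of weak type $(1,1)$.

Like Seeger, Tao and Wright \cite{STW,STW2}, whose terminology we borrow, we balance a \emph{length}, which bounds an exceptional set, against a \emph{thickness}, which bounds an $L^2$ norm. They decompose the function until the product of the two is comparable to its mass. We use a stopping time for the function and the kernel together, that is, for a measure on $\R^2\times\T$, with tubes of all eccentricities in place of cubes. The stopping time runs from large scales to small ones, as in Christ \cite{C}. Exceptional sets that depend on a direction also occur in the work of Cladek and Krause \cite{CK}, and the frequency localization of narrow sectors is familiar from Seeger \cite{S}.

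We recall the earlier work related to (ii). Christ \cite{C} proved the weak type $(1,1)$ bound for $M_\Omega$ in the plane when $\Omega\in L^q$, $q>1$. Christ and Rubio de Francia \cite{CR} obtained it for $\Omega\in L\log L$ in all dimensions. To our knowledge no Orlicz condition weaker than $L\log L$ was known to suffice for either $M_\Omega$ or $\mu_\Omega$. We do not claim that the exponent in (ii) is optimal. Our orthogonality argument is two-dimensional and gives nothing new in higher dimensions.

\emph{Notation.} The relation $A\lesssim B$ means $A\le CB$ with $C$ absolute, or depending only on a decay exponent $N$. We put $\jm=1+|m|$ and $\widehat u(\xi)=\int u(x)e^{-ix\cdot\xi}dx$. The space $L(\log L)^{1/2}$ carries the Luxemburg norm of the convex function
\[
\Phi(t)=t\log^{1/2}(e+t).
\]

\section{Length and thickness}

Fix a large integer $n$; no constant will depend on it. An \emph{arc} is a dyadic subinterval of $\T=[0,1)$ of length at least $2^{-n}$. A function on $\T$ is \emph{granular} if it is constant on each arc of length $2^{-n}$.

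For an arc $I$ let $e_I$ be the value of $e(\theta)$ at its left endpoint, and define
\[
\Lambda_I(u_1,u_2)=u_1e_I+|I|u_2e_I^\perp .
\]
Let $\mathcal T(I,j)$ consist of the images under $\Lambda_I$ of the dyadic squares of side $2^j$. We call $T\in\mathcal T(I,j)$ a \emph{tube} and write $I(T)=I$, $j(T)=j$. Thus $|T|=4^j|I|$, and the tubes with $I=\T$ are the dyadic squares. If $30T$ denotes the concentric dilate, then
\begin{equation}\label{seg}
y+re(\theta)\in30T\qquad\text{for } y\in T,\ \theta\in I(T),\ 0\le r\le2^{j(T)+1}.
\end{equation}

Let $f=\sum_{y\in Y}a_y\delta_y$, with $Y\subset\R^2$ finite and $a_y\ne0$. Write $|f|=\sum|a_y|\delta_y$ and $\|f\|=\sum|a_y|$. Let $\omega\ge0$ be granular with $\int\omega\le1$, and consider the measure
\[
\nu=|f|\otimes\omega\,d\theta\quad\text{on } Y\times\T .
\]
Suppose that $\kappa:Y\times\T\to\Z$ is granular in $\theta$. Its \emph{length} is
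\[
\lambda(\kappa)=\inf\sum_T|T|,
\]
where the infimum is over the finite families of tubes such that each $(y,\theta)\in Y\times\T$ lies in $T\times I(T)$ for a member $T$ with $j(T)\ge\kappa(y,\theta)$. Its \emph{thickness} is
\[
\Theta(\kappa)=\sup_T\frac{\nu\{(y,\theta)\in T\times I(T):\kappa(y,\theta)<j(T)\}}{|T|},
\]
with the supremum over all tubes.

One should think of $\kappa(y,\theta)$ as the last scale at which the ray from $y$ in the direction $\theta$ is discarded. Raising $\kappa$ increases the length and decreases the thickness. We need a choice with $\lambda(\kappa)\Theta(\kappa)\lesssim\|f\|$, which is the analogue of the generalized boxes in \cite{STW}.

We start from the maximal dyadic squares $Q$ with $|f|(Q)>|Q|$. They are disjoint, cover $Y$, and satisfy $|f|(Q)\le4|Q|$ and $\sum|Q|\le\|f\|$. Let $2^{j_0(y)}$ be the side of the one containing $y$. For $T\in\mathcal T(I,j)$ and $s\ge0$ we have
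\begin{equation}\label{cz}
|f|\big(\{y\in T:j_0(y)\le j-s\}\big)\lesssim4^j(|I|+2^{-s}),
\end{equation}
since the squares involved lie in the $2^{j-s+1}$-neighborhood of $T$. Put
\[
s(\theta)=\lceil\log_2(2+\omega(\theta))\rceil .
\]

\begin{proposition}
There is a function $\kappa$ as above with
\begin{equation}\label{window}
j_0(y)\le\kappa(y,\theta)\le j_0(y)+s(\theta)
\end{equation}
and
\begin{equation}\label{box}
\lambda(\kappa)\le2\|f\|,\qquad\Theta(\kappa)\lesssim1 .
\end{equation}
\end{proposition}

\begin{proof}
For each tube $T$ let
\[
E_T=\{(y,\theta)\in(Y\cap T)\times I(T):\ j_0(y)<j(T)\le j_0(y)+s(\theta)\}.
\]
Only finitely many of these sets are nonempty. Examine the corresponding tubes one at a time, in an order in which $j(T)$ does not increase. When $T$ is examined, let $F_T$ be the part of $E_T$ not contained in $F_{T'}$ for any previously selected $T'$. Select $T$ if $\nu(F_T)>|T|$.

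The sets $F_T$ of the selected tubes are disjoint. Put $\kappa=j(T)$ on each of them, and $\kappa(y,\theta)=j_0(y)$ elsewhere. This function is granular in $\theta$ and satisfies \eqref{window}. The selected tubes have total area at most $\nu(Y\times\T)\le\|f\|$. Together with the squares $Q$ they form an admissible family, so $\lambda(\kappa)\le2\|f\|$.

Now fix $T\in\mathcal T(I,j)$ and consider the pairs $(y,\theta)\in T\times I$ with $\kappa(y,\theta)<j$. Those in $E_T$ belong to $F_T$, because all earlier tubes $T'$ have $j(T')\ge j$. There are no such pairs if $T$ was selected, and otherwise their measure is at most $|T|$. Those outside $E_T$ have $j_0(y)<j$ and hence $j_0(y)<j-s(\theta)$. By \eqref{cz} their measure is bounded by a constant times
\[
4^j\int_I\omega(\theta)\big(|I|+2^{-s(\theta)}\big)\,d\theta\le2\cdot4^j|I|=2|T| .\qedhere
\]
\end{proof}

\section{Basic reductions}

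Choose a smooth $\chi\ge0$, supported in $[1/2,2]$, with $\sum_j\chi(2^{-j}r)=1$ for $r>0$. For $g\in L^1(\T)$ and $j,m\in\Z$ define $K_j^m[g]\in L^1(\R^2)$ by
\[
\int K_j^m[g](x)u(x)\,dx=\iint g(\theta)\chi(r)e^{imr}u(2^jre(\theta))\,dr\,d\theta ,
\]
and put
\[
G_\Omega f=\Big(\sum_{j,m}\jm^{-2}\,|K_j^m[\Omega]*f|^2\Big)^{1/2}.
\]

We first check that $\mu_\Omega f\lesssim G_\Omega f$ almost everywhere. Fix $x$ such that $F(r)=\int\Omega(\theta)f(x-re(\theta))\,d\theta$ is locally integrable on $[0,\infty)$. Let
\[
v_j(t)=\int_0^t\chi(r)F(2^jr)\,dr,\qquad z_{j,m}=K_j^m[\Omega]*f(x),\qquad G_j^2=\sum_m\jm^{-2}|z_{j,m}|^2 .
\]
Then $v_j=0$ on $[0,1/2]$ and $v_j=z_{j,0}$ on $[2,\infty)$. For $m\ne0$,
\[
\int_0^{2\pi}v_j(t)e^{imt}dt=\frac{z_{j,0}-z_{j,m}}{im}.
\]
By Parseval's identity $v_j$ differs from its mean by $O(G_j)$ in $L^2[0,2\pi]$. Since $v_j$ vanishes on $[0,1/2]$, the mean is also $O(G_j)$. Thus the norm of $v_j(t)/t$ in $L^2([2^l,2^{l+1}],dt/t)$ is $O(2^{-|l|}G_j)$ for every $l\in\Z$. As
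\[
\frac1t\int_0^tF(r)\,dr=\sum_j\frac{v_j(2^{-j}t)}{2^{-j}t},
\]
Young's inequality on $\Z$ gives $\mu_\Omega f(x)^2\lesssim\sum_jG_j^2$, as claimed.

Next, with $c=\int|\Omega|$ and $M_{HL}$ the Hardy--Littlewood maximal operator,
\[
M_\Omega f\lesssim\sup_jK_j^0[|\Omega|]*|f|\lesssim G_{|\Omega|-c}|f|+c\,M_{HL}f .
\]
By homogeneity, both parts of the Theorem therefore follow from
\begin{equation}\label{goal}
|\{G_\Omega f>1\}|\lesssim\|f\|_1\qquad\text{when }\textstyle\int\Omega=0,\ \|\Omega\|_X\le1 .
\end{equation}

For an arc $I$ with $|I|>2^{-n}$ and halves $I',I''$ let
\[
h_I=|I|^{-1}(\1_{I'}-\1_{I''}),\qquad c_I(g)=\int_{I'}g-\int_{I''}g .
\]
A granular function has the Haar expansion $g=\int g+\sum_Ic_I(g)h_I$. The dyadic Hardy space is normed, on functions of mean zero, by $\|\mathcal Sg\|_1$. Here $\mathcal Sg=(\sum_I|c_I(g)h_I|^2)^{1/2}$, with the sum over all dyadic intervals. By Mei's theorem \cite{M}, $H^1(\T)$ is the sum of the dyadic Hardy space and its translate by $1/3$, with equivalent norms. By rotation invariance it thus suffices to prove \eqref{goal} under either of the assumptions
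\begin{equation}\label{hyp}
\int\Phi(|\Omega|)\le1\qquad\text{or}\qquad\int\mathcal S\Omega\le1 .
\end{equation}

We may also assume that $\Omega$ is granular and that $f$ is a finite sum of point masses, as in \S2. Indeed, by monotone convergence we need only treat finitely many $(j,m)$ at a time. Replacing $\Omega$ by its averages over the arcs of length $2^{-n}$ preserves \eqref{hyp}, and the kernels converge in $L^1$ as $n\to\infty$. If $f$ has compact support and we move its mass in each square of a fine grid to the center, then the total variation does not increase. The convolutions with any fixed $L^1$ kernel converge in $L^1$ as the mesh tends to zero.

\subsection*{The $L^2$ inequality}
Both cases rest on the following estimate, which is proved in \S4. Let $c_I(y,k)\in\mathbb C$ and $p_I(y,k)\ge0$ be given for arcs $I$ with $|I|>2^{-n}$, $y\in Y$ and $k\in\Z$. Assume that only finitely many are nonzero, that $c_I(y,k)=0$ whenever $p_I(y,k)=0$, and that
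\begin{equation}\label{thin}
\sum_{y\in Y\cap T}\ \sum_{k<j}|a_y|\,p_I(y,k)\lesssim|T|\qquad\text{for all } I,\ j\text{ and }T\in\mathcal T(I,j).
\end{equation}
Put
\[
H_j^m=\sum_I\sum_y\sum_{k<j}a_y\,c_I(y,k)\,K_j^m[h_I](\cdot-y).
\]
Then, with the convention $0/0=0$,
\begin{equation}\label{main}
\sum_j\|H_j^m\|_2^2\lesssim\jm^{3/4}\sum_y|a_y|\sum_{I,k}\frac{|c_I(y,k)|^2}{p_I(y,k)} .
\end{equation}
Note that $\sum_m\jm^{-2}\jm^{3/4}<\infty$.

\subsection*{Kernels in $L(\log L)^{1/2}$}
Apply the Proposition with $\omega=\Phi(|\Omega|)$. Since $s(\theta)\lesssim\log(e+|\Omega(\theta)|)$,
\begin{equation}\label{root}
\int|\Omega(\theta)|\,s(\theta)^{1/2}d\theta\lesssim1 .
\end{equation}
By \eqref{seg} and \eqref{box}, there is a set $V$ with $|V|\lesssim\|f\|$ that contains $y+re(\theta)$ whenever $y\in Y$ and $0\le r\le2^{\kappa(y,\theta)+1}$. Let
\[
\Omega_{y,k}=\Omega\,\1_{\{\kappa(y,\cdot)=k\}},\qquad c_I(y,k)=c_I(\Omega_{y,k}),\qquad p_I(y,k)=\int_I\Phi(|\Omega_{y,k}|).
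\]
Then \eqref{thin} follows from $\Theta(\kappa)\lesssim1$. For $k\ge j$ the function $K_j^m[\Omega_{y,k}](\cdot-y)$ vanishes off $V$. Expanding the other pieces in the Haar system, we find that off $V$
\begin{equation}\label{split}
K_j^m[\Omega]*f=H_j^m+P_j^m,\qquad P_j^m=\sum_ya_y\gamma_j(y)K_j^m[1](\cdot-y),
\end{equation}
where $\gamma_j(y)=\int_{\{\kappa(y,\cdot)<j\}}\Omega$.

We deal with $P_j^m$ first. By \eqref{window}, $\gamma_j(y)=0$ for $j\le j_0(y)$. If $j=j_0(y)+i$ with $i\ge1$, then $\int\Omega=0$ and \eqref{window} give
\[
|\gamma_j(y)|\le\eta_i:=\int_{\{s\ge i\}}|\Omega| .
\]
Minkowski's inequality and \eqref{root} show that $\sum_{i\ge1}\eta_i^2\lesssim1$. Moreover $|K_j^m[1]|\lesssim4^{-j}\1_{\{|x|\le2^{j+1}\}}$, so \eqref{cz} with $I=\T$ implies
\[
\sum_{y:\,j_0(y)<j}|a_y|\,|K_j^m[1](x-y)|\lesssim1 .
\]
By the Cauchy--Schwarz inequality in $y$ we obtain, uniformly in $m$,
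\begin{equation}\label{mean}
\sum_j\|P_j^m\|_2^2\lesssim\sum_y|a_y|\sum_j|\gamma_j(y)|^2\lesssim\|f\| .
\end{equation}

To bound the right side of \eqref{main} we use a convexity argument. The exponent $1/2$ enters here: a second primitive of $1/\Phi$ grows like $\Phi$ itself.

\begin{lemma}\label{entropy}
If $g$ is granular and $\beta=\int|g|\le1$, then
\[
\sum_I\frac{|c_I(g)|^2}{\int_I\Phi(|g|)}\lesssim\int\Phi(|g|)+\beta\log(e/\beta).
\]
\end{lemma}

\begin{proof}
Both $\Phi$ and $\beta\mapsto\beta\log(e/\beta)$, $0\le\beta\le1$, are increasing. We may therefore treat the positive and negative parts of $\operatorname{Re}g$ and $\operatorname{Im}g$ separately, and assume $g\ge0$. Let
\[
B(t)=\int_0^t\int_1^u\frac{dv}{\Phi(v)}\,du .
\]
Then $B''=1/\Phi$, $B(t)\lesssim\Phi(t)$ for $t\ge0$, and $-B(t)\le t\log(e/t)$ for $t\le1$.

Suppose that $g$ has average $u>0$ on $I$. Its averages on the two halves are $u\pm d$, where $d=c_I(g)/|I|$ and $|d|\le u$. By Taylor's formula and Jensen's inequality,
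\[
|I|\Big(\frac{B(u+d)+B(u-d)}2-B(u)\Big)\ge\frac{|I|d^2}{2\Phi(2u)}
\gtrsim\frac{c_I(g)^2}{|I|\Phi(u)}\ge\frac{c_I(g)^2}{\int_I\Phi(g)} .
\]
Summed over $I$, the left side telescopes to $\int B(g)-B(\beta)$.
\end{proof}

Fix $y$ and let $\beta_i=\int|\Omega_{y,j_0(y)+i}|$ for $i\ge0$. Distinguishing whether or not $\beta_i\ge e^{-\sqrt i}$, we get
\[
\beta_i\log(e/\beta_i)\lesssim(1+\sqrt i\,)\beta_i+e^{-\sqrt i/2}.
\]
The functions $\Omega_{y,j_0(y)+i}$ have disjoint supports, and $s(\theta)\ge i$ on the $i$th of them. So $\sum_i\beta_i\log(e/\beta_i)\lesssim1$ by \eqref{root}, and Lemma \ref{entropy} yields
\begin{equation}\label{coef}
\sum_{I,k}\frac{|c_I(y,k)|^2}{p_I(y,k)}\lesssim1\qquad\text{for every } y\in Y.
\end{equation}
Combining \eqref{main}, \eqref{split}, \eqref{mean} and \eqref{coef} gives
\begin{equation}\label{off}
\int_{\R^2\setminus V}(G_\Omega f)^2\,dx\lesssim\|f\| .
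\end{equation}
Since $|V|\lesssim\|f\|$, Chebyshev's inequality proves \eqref{goal} in this case.

\subsection*{Kernels in $H^1$}
Now assume $\int\mathcal S\Omega\le1$. We use the standard atomic decomposition by level sets of the square function. For $i\in\Z$ let $O_i=\{\mathcal S\Omega>2^i\}$, and let $\mathcal D_i$ be the set of arcs with $c_I(\Omega)\ne0$ and
\[
|I\cap O_i|>|I|/2\ge|I\cap O_{i+1}| .
\]
Each arc with $c_I(\Omega)\ne0$ belongs to exactly one $\mathcal D_i$. The union $U_i$ of the arcs in $\mathcal D_i$ has measure at most $2|O_i|$, so
\begin{equation}\label{atoms}
\sum_{I\in\mathcal D_i}\frac{|c_I(\Omega)|^2}{|I|}\le2\int_{U_i\setminus O_{i+1}}(\mathcal S\Omega)^2\lesssim4^i|O_i| .
\end{equation}
Also $\sum_i2^i|O_i|\lesssim1$.

Let $J$ be a maximal arc of $\mathcal D_i$. The tubes with $I(T)=J$ form a dyadic grid. Select the maximal ones for which $2^i|J|\,|f|(T)>|T|$. They cover $Y$ and have total area at most $2^i|J|\,\|f\|$. Let $\kappa_J(y)=j(T)$ for the selected tube containing $y$. Let $V$ be the union of the sets $30T$ over all $i$, $J$ and selected $T$. Then $|V|\lesssim\sum_i2^i|U_i|\,\|f\|\lesssim\|f\|$.

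For $I\in\mathcal D_i$ with $I\subset J$ put
\[
c_I(y,k)=c_I(\Omega),\qquad p_I(y,k)=2^i|I|\qquad\text{if } k=\kappa_J(y),
\]
and let all other $c_I(y,k)$ and $p_I(y,k)$ be zero. By \eqref{seg}, $K_j^m[\Omega]*f=H_j^m$ off $V$.

A tube $T\in\mathcal T(I,j)$ is covered by $O(1)$ tubes $T'\in\mathcal T(J,j)$. If $T'$ contains a point $y$ with $\kappa_J(y)<j$, then $|f|(T')\le2^{-i}4^j$ by maximality. This proves \eqref{thin}. Finally \eqref{coef} follows from \eqref{atoms}. Thus \eqref{main} again gives \eqref{off}, and hence \eqref{goal}.

\section{Proof of \eqref{main}}

We split each kernel into pieces on the Fourier side. Pieces belonging to different arcs will have small overlap, and a single arc will be treated by an affine change of variables and the following lemma. For a function $A$ on $\R^2$ put
\[
\|A\|_W^2=\sum_{l\in\Z^2}\ \sup_{l+[0,1)^2}|A|^2 .
\]

\begin{lemma}\label{onearc}
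Let $\nu_k$, $k\in\Z$, be finite positive measures on $\R^2$, all but finitely many zero. Assume that $\sum_{k<j}\nu_k(Q)\lesssim|Q|$ for every $j$ and every dyadic square $Q$ of side $2^j$. Let $b_k\in L^2(\nu_k)$, and let $A$ be supported in $\{2^{-S}\le|\zeta|\le2^S\}$, where $S\ge1$. Then
\[
\sum_j\int|A(2^j\zeta)|^2\Big|\sum_{k<j}\widehat{b_k\nu_k}(\zeta)\Big|^2d\zeta\lesssim S^2\|A\|_W^2\sum_k\int|b_k|^2d\nu_k .
\]
\end{lemma}

\begin{proof}
Write $E_k=\int|b_k|^2d\nu_k$. Let $\psi$ be a real even Schwartz function with $\widehat\psi=1$ on $\{|\zeta|\le2\}$ and $\widehat\psi=0$ on $\{|\zeta|\ge4\}$. Put $\psi_j=4^{-j}\psi(2^{-j}\cdot)$.

For $k\le j$ the hypothesis gives $|\psi_j|*\nu_k\lesssim1$. Hence $\|\psi_j*(b_k\nu_k)\|_2^2\lesssim E_k$ by the Cauchy--Schwarz inequality. We may multiply $b_k$ here by any character, so the integral of $|\widehat{b_k\nu_k}|^2$ over any square of side $2^{-j}$ is $O(E_k)$. Therefore
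\begin{equation}\label{single}
\int|A(2^j\zeta)|^2|\widehat{b_k\nu_k}(\zeta)|^2d\zeta\lesssim\|A\|_W^2E_k,\qquad k\le j .
\end{equation}

Let $g_k=\psi_k*(b_k\nu_k)$ and $g=\sum_kg_k$. We have just seen that $\|g_k\|_2^2\lesssim E_k$. By hypothesis $\sum_k\nu_k\otimes\delta_{2^k}$ is a Carleson measure on the upper half space. Carleson's embedding theorem \cite[Ch.~II]{St2} gives $\sum_k\int|\psi_k*u|^2d\nu_k\lesssim\|u\|_2^2$, and by duality
\[
\|g\|_2^2\lesssim\sum_kE_k .
\]

On the support of $A(2^j\cdot)$ the factor $\widehat\psi(2^k\zeta)$ equals $1$ if $k<j-S-2$ and $0$ if $k>j+S+2$. On that set, therefore,
\[
\sum_{k<j}\widehat{b_k\nu_k}=\widehat g-\sum_{|k-j|\le S+2}\widehat{g_k}+\sum_{j-S-2\le k<j}\widehat{b_k\nu_k}.
\]
Since $\sum_j|A(2^j\zeta)|^2\lesssim S\|A\|_W^2$, the first term contributes $O(S\|A\|_W^2\sum_kE_k)$. Each of the two sums has $O(S)$ terms, and each $k$ occurs for $O(S)$ values of $j$. By the bound for $g_k$ and \eqref{single}, they contribute $O(S^2\|A\|_W^2\sum_kE_k)$.
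\end{proof}

Fix $m$. We have $\widehat{H_j^m}(\xi)=\sum_Iw_I(2^j\xi)\widehat{\sigma_{I,j}}(\xi)$, where
\[
w_I(\xi)=\int h_I(\theta)\,\widehat\chi(\xi\cdot e(\theta)-m)\,d\theta,\qquad
\sigma_{I,j}=\sum_y\sum_{k<j}a_yc_I(y,k)\delta_y .
\]
Let $D_I(\xi)=1+\inf_{\theta\in I}|\xi\cdot e(\theta)-m|$. Since $\int h_I=0$ and $\int|h_I|=1$, for every $N$
\begin{equation}\label{symbol}
|w_I(\xi)|\lesssim\min\{1,|I||\xi|\}\,D_I(\xi)^{-N}.
\end{equation}
For each $I$ we partition $\R^2\setminus\{0\}$ into the sets
\[
\Gamma_I^{q,i}=\{\xi:\ 2^q\le|I||\xi|<2^{q+1},\ \ 2^i\le D_I(\xi)<2^{i+1}\},\qquad q\in\Z,\ i\ge0 .
\]

\subsection*{Overlap of different arcs}
We claim that
\begin{equation}\label{overlap}
\sum_I\1_{\Gamma_I^{q,i}}(\xi)\lesssim1+\jm^{1/2}2^{i-q}.
\end{equation}
Given $\xi$ and $q$, all contributing arcs have the same length, comparable to $2^q/|\xi|$. They all meet
\[
Z=\{\theta:|\xi\cdot e(\theta)-m|\le2^{i+1}\},
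\]
which is a union of at most two intervals of $\T$. If $|\xi|\ge2(|m|+2^{i+1})$, then the $\theta$-derivative of $\xi\cdot e(\theta)$ is of size $|\xi|$ on $Z$, and $|Z|\lesssim2^i/|\xi|$. Otherwise $|\xi|\lesssim2^i\jm$, and we use the bound $|Z|\lesssim(2^i/|\xi|)^{1/2}$, which always holds. In both cases $|Z|\lesssim\jm^{1/2}2^i/|\xi|$, and \eqref{overlap} follows.

\subsection*{Estimate for one arc}
We pass to the variable $\zeta=\Lambda_I^*\xi=(\xi\cdot e_I,|I|\,\xi\cdot e_I^\perp)$ and define
\[
A_I^{q,i}(\zeta)=w_I(\xi)\1_{\Gamma_I^{q,i}}(\xi).
\]
On the support of this function,
\begin{equation}\label{supp}
|\zeta|\ge2^q,\qquad|\zeta_1-m|\lesssim2^i+2^q,\qquad|\zeta_2|\lesssim2^q .
\end{equation}
Hence the support condition of Lemma \ref{onearc} holds with
\[
S=S_{q,i}=C(1+|q|+i+\log\jm).
\]
We show that
\begin{equation}\label{W}
\|A_I^{q,i}\|_W^2\lesssim B_{q,i}^2:=\min\{4^q2^{-Ni},\ 1,\ \jm2^{-q}\}.
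\end{equation}
By \eqref{supp} the support meets $O(2^i\max\{1,4^q\})$ unit squares, so the first bound follows from \eqref{symbol}.

For the other two, note that $w_I(\xi)=\widehat\Psi(\zeta)$, where
\[
\Psi(u)=|I|\,K_0^m[h_I](\Lambda_Iu),\qquad K_0^m[h_I](re(\theta))=\frac{h_I(\theta)\chi(r)e^{imr}}{2\pi r}.
\]
The function $\Psi$ is bounded by an absolute constant and supported in a fixed disc. It has jumps along at most three line segments, and elsewhere its gradient is $O(\jm)$ because $\|\Lambda_I\|\le1$. So its total variation is $O(\jm)$, and $\|\Psi(\cdot+v)-\Psi\|_2^2\lesssim\jm|v|$. Averaging over $|v|\le1/R$ and using Plancherel's theorem, we get
\[
\int_{|\zeta|\ge R}|\widehat\Psi|^2d\zeta\lesssim\jm/R,\qquad\text{as well as}\qquad\int|\widehat\Psi|^2d\zeta\lesssim1 .
\]
The same reasoning applies to $u^\gamma\Psi(u)$ for $|\gamma|\le2$, so both bounds hold for $\partial^\gamma\widehat\Psi$. The Sobolev inequality on each unit square now gives the remaining two bounds in \eqref{W}.

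Apply Lemma \ref{onearc} with
\[
\nu_k=|I|^{-1}\sum_y|a_y|\,p_I(y,k)\,\delta_{\Lambda_I^{-1}y},\qquad
b_k(\Lambda_I^{-1}y)=|I|\,\frac{a_y}{|a_y|}\,\frac{c_I(y,k)}{p_I(y,k)} .
\]
Its hypothesis on the $\nu_k$ is exactly \eqref{thin}. Moreover $\widehat{\sigma_{I,j}}(\xi)=\sum_{k<j}\widehat{b_k\nu_k}(\zeta)$ and $d\xi=|I|^{-1}d\zeta$. We obtain
\begin{equation}\label{arc}
\sum_j\int\big|(w_I\1_{\Gamma_I^{q,i}})(2^j\xi)\,\widehat{\sigma_{I,j}}(\xi)\big|^2d\xi
\lesssim S_{q,i}^2B_{q,i}^2\sum_{y,k}|a_y|\frac{|c_I(y,k)|^2}{p_I(y,k)} .
\end{equation}

\subsection*{Summation}
Use Plancherel's theorem, Minkowski's inequality in $(q,i)$, and the Cauchy--Schwarz inequality in $I$. By \eqref{overlap} and \eqref{arc},
\[
\Big(\sum_j\|H_j^m\|_2^2\Big)^{1/2}\lesssim C_m\Big(\sum_{I,y,k}|a_y|\frac{|c_I(y,k)|^2}{p_I(y,k)}\Big)^{1/2},
\]
where
\[
C_m=\sum_{q\in\Z}\sum_{i\ge0}\big(1+\jm^{1/2}2^{i-q}\big)^{1/2}S_{q,i}B_{q,i}.
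\]
Take $N=128$. For $q\le0$ the first bound in \eqref{W} shows that the summand is $O(\jm^{1/4}S_{q,i}2^{q/2-i})$. For $q>0$ a geometric mean of the three bounds gives
\[
B_{q,i}^2\le(4^q2^{-Ni})^{1/32}(\jm2^{-q})^{1/8}=\jm^{1/8}2^{-q/16}2^{-4i},
\]
so the summand is $O(\jm^{5/16}S_{q,i}2^{-q/32-i})$. Hence
\[
C_m\lesssim\jm^{5/16}(1+\log\jm)\lesssim\jm^{3/8}.
\]
This proves \eqref{main}, and with it the Theorem.\qed

\end{document}
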